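\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title[Exponential concentration on closed surfaces]
{Exponential concentration for the focusing cubic Schr\"odinger equation on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
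\subjclass[2020]{35Q55, 35B40, 35B44, 58J90}
\keywords{Focusing nonlinear Schr\"odinger equation, critical mass, Sobolev growth, Gauss curvature, infinite-time concentration}
\begin{document}
\begin{abstract}
Let $\Sigma$ be a closed Riemannian surface whose Gauss curvature has a nonzero minimum. This includes every metric when the Euler characteristic is negative, every non-flat metric when it is zero, and an open dense set of metrics when it is positive. We prove that the focusing cubic Schr\"odinger equation on $\Sigma$ has a smooth solution, defined for all positive times, whose $H^s$ norm is asymptotic to a constant times $e^{s\kappa t}$ for every $s>0$. The solution has the mass of the Euclidean ground state, and $\kappa$ is given explicitly by the curvature. On a hyperbolic surface the mass can concentrate along any prescribed geodesic, and the rates are unbounded. We also find the sharp energy threshold for blow-up at critical mass on every closed surface. These results come from a reduction, valid to all orders in the concentration scale, to an ordinary differential system for the centre and the scale.
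\end{abstract}
\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a smooth, closed, connected Riemannian surface, with Laplace--Beltrami operator $\Delta$ and Gauss curvature $K$. We study
\begin{equation}\label{nls}
 i\partial_tu+\Delta u+|u|^2u=0,\qquad x\in\Sigma .
\end{equation}
Smooth solutions preserve
\[
 M(u)=\int_\Sigma|u|^2,\qquad E(u)=\frac12\int_\Sigma|\nabla u|^2-\frac14\int_\Sigma|u|^4 ,
\]
and we put $\|u\|_{H^s}=\|(1-\Delta)^{s/2}u\|_{L^2}$. Let $Q$ be the positive radial solution of $-\Delta Q+Q-Q^3=0$ on $\R^2$ \cite{Kwong}, and set
\[
 m=\int Q^2,\qquad I_2=\int|y|^2Q^2,\qquad G_k=\int|y|^k|\nabla Q|^2 .
\]

Can a global solution of the cubic Schr\"odinger equation on a compact space have unbounded Sobolev norms? The question goes back to Bourgain \cite{Bourgain}. For \eqref{nls}, Chen \cite{Chen} recently found such a solution on the square flat torus. It has mass $m$, and its $H^s$ norm grows like $(\log t)^s$ because the concentrating profile feels its periodic images. We answer the question for \eqref{nls} on all closed surfaces outside one degenerate class. No symmetry or arithmetic structure is needed, and the growth is exponential.

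The rate involves two universal constants. Let $\varphi$ be the radial decaying solution of
\begin{equation}\label{phi}
 L_+\varphi=-\tfrac14\dv(|y|^2\nabla Q),\qquad L_+=-\Delta+1-3Q^2,
\end{equation}
and put
\begin{equation}\label{constants}
 c_1=\frac4{I_2}\int\varphi\,L_+\varphi,\qquad c_2=\frac{G_4}{12I_2}.
\end{equation}
Although $L_+$ has a negative eigenvalue, $c_1$ is positive; see Lemma~\ref{sign}.

\begin{theorem}\label{main}
Let $x_0$ be a critical point of $K$ such that
\[
 \kappa^2:=c_1K(x_0)^2+c_2\Delta K(x_0)>0,\qquad\kappa>0 .
\]
Then \eqref{nls} has a solution $u\in C^\infty([0,\infty)\times\Sigma)$ with $M(u)=m$ and $E(u)=-G_2K(x_0)/8$, such that $|u(t)|^2\rightharpoonup m\delta_{x_0}$ as $t\to+\infty$. There is $A>0$ such that, for every $s>0$,
\begin{equation}\label{growth}
 \|u(t)\|_{H^s(\Sigma)}\sim\|Q\|_{\dot H^s(\R^2)}\,\big(Ae^{\kappa t}\big)^s\qquad(t\to+\infty).
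\end{equation}
If $\min K\ne0$, every minimum point of $K$ satisfies the hypothesis.
\end{theorem}

The last assertion holds because $\Delta K\ge0$ at a minimum. By the Gauss--Bonnet formula, the theorem therefore applies to every metric on a surface of negative Euler characteristic, and to every non-flat torus or Klein bottle. It also applies to the round sphere and to every positively curved surface. The metrics left out have $K\ge0$, with $K$ and $\Delta K$ vanishing together somewhere. We do not settle that case, which contains the flat torus of \cite{Chen}. We also make no assertion about negative times.

The concentration point need not stand still.

\begin{theorem}\label{geodesic}
\textup{(i)} Suppose that $K$ is constant. Let $c:\R\to\Sigma$ be a geodesic of speed $\sigma\ge0$, and assume that $\kappa^2:=c_1K^2-\frac12K\sigma^2>0$. Then there is a smooth solution on $[0,\infty)$, of mass $m$, which satisfies \eqref{growth} and
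\[
 \int_\Sigma\psi|u(t)|^2-m\psi(c(t))\longrightarrow0\qquad\text{for every }\psi\in C(\Sigma).
\]

\textup{(ii)} Suppose that $K<0$ everywhere. For every $\kappa>0$ there is a smooth solution on $[0,\infty)$, of mass $m$, with $\|u(t)\|_{H^1}\ge e^{\kappa t}$ for all large $t$.
\end{theorem}

On a hyperbolic surface every geodesic is admissible in (i). Taking an equidistributed one gives a solution which concentrates exponentially while the time averages of $|u(t)|^2$ tend to the uniform density.

Let us compare with earlier work on Sobolev growth. The Cauchy theory on compact surfaces is due to Burq, G\'erard and Tzvetkov \cite{BGT04}. Planchon, Tzvetkov and Visciglia \cite{PTV} proved that higher norms grow at most polynomially when the $H^1$ norm stays bounded. Lower bounds have been obtained on flat spaces, through resonances between Fourier modes. For the defocusing equation on the square torus, arbitrarily large finite amplification was proved in \cite{CKSTT} and quantified in \cite{GK}. Unbounded orbits were found by Hani \cite{Hani} for modified nonlinearities and by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} on $\R\times\mathbb T^d$. Very recently Chen \cite{ChenDefocusing} obtained them for the defocusing equation on the square torus itself. We know of no earlier unbounded global orbit for the cubic equation on a curved closed surface, nor of an exponentially growing one on any closed surface.

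Our solutions belong to the theory of critical-mass concentration. On $\R^2$ the threshold $m$ was identified by Weinstein \cite{W83}, and the solutions of that mass which blow up in finite time were classified by Merle \cite{Merle93}. Finite-time analogues were constructed on flat domains and tori in \cite{BGT03}, under flatness conditions on variable coefficients in \cite{BCD}, and at nondegenerate maxima of an inhomogeneous nonlinearity by Rapha\"el and Szeftel \cite{RS}. Boulenger \cite{Boulenger} treated rotationally symmetric surfaces. Logarithmic concentration in infinite time goes back to the interacting bubbles of Martel and Rapha\"el \cite{MR}. With an external repulsive harmonic potential on the plane, exponential concentration follows from the lens transform of \cite{Carles}. The role of curvature in locating concentrated standing waves is known from \cite{BP,MP}. Effective equations for the centre of a soliton were derived, on finite time intervals, in \cite{FGJS,Stuart}, among other works.

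\subsection*{The reduced motion and the energy threshold}

Consider a copy of $Q$ at scale $\lambda$, centred at $x$. If it is placed on $\Sigma$ by an area-preserving chart, its mass and its $L^4$ norm are exactly Euclidean, and curvature enters only through the gradient term. The resulting equations of motion are, to leading order,
\begin{equation}\label{leading}
 D_t\dot x=\frac{G_2}{2m}\nabla K(x),\qquad\ddot\lambda=q(x,\dot x)\lambda,
\end{equation}
where $D_t$ is the covariant derivative and
\begin{equation}\label{q}
 q(x,v)=c_1K(x)^2+c_2\Delta K(x)-\tfrac12K(x)|v|^2 .
\end{equation}
The term $c_1K^2$ is the second-order response of the profile to the curvature, so it has the same sign on the sphere and on a hyperbolic surface. Where $q>0$, the scale equation has a decaying exponential solution. On a flat torus every term of the expansion vanishes, and the effect found in \cite{Chen} lies beyond all orders.

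We continue \eqref{leading} to all orders in $\lambda$. We then prove that each orbit along which $\lambda$ tends to zero at least exponentially is followed by an exact solution, with an error smaller than every power of $\lambda$ (Theorem~\ref{shadow}). The linearized frequencies have size $\lambda^{-2}$, so a direct stability estimate would lose a double exponential in time. We show instead that the distance to the family of profiles loses only a fixed power of $\lambda$, which the all-order approximation absorbs.

Orbits which reach $\lambda=0$ in finite time are covered too. They lead to the following sharp statement, which holds without any condition on the metric.

\begin{theorem}\label{threshold}
Put $E_*=-\frac18G_2\max K$.

\textup{(i)} Every smooth solution with $M(u)=m$ and $E(u)<E_*$ is global and bounded in $H^1$.

\textup{(ii)} For every $x_0\in\Sigma$ and $E_0>-\frac18G_2K(x_0)$, there is a smooth solution with mass $m$ and energy $E_0$ which blows up at a finite time $T$, with $|u(t)|^2\rightharpoonup m\delta_{x_0}$ and
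\[
 (T-t)^2\|\nabla u(t)\|_{L^2}^2\longrightarrow\frac{mI_2}{8E_0+G_2K(x_0)} .
\]
In particular, blow-up occurs at every energy above $E_*$.
\end{theorem}

When $K$ is a nonzero constant, the solution of Theorem~\ref{main} has energy exactly $E_*$.

Several devices are borrowed. Solving backwards from terminal data is due to Merle \cite{Merle90}. Choosing the parameter laws order by order, so that the profile equation can be solved, follows \cite{RS}. Our orthogonality conditions are those of \cite{MR,Chen}, and as in \cite{Chen} the exact mass controls the remaining direction. The momentum term in our energy is in the spirit of \cite{MM}, and the higher-order correction is a modified energy of the kind used in \cite{PTV}.

Section~\ref{profile} builds the profile and the reduced system. Section~\ref{terminal} turns reduced orbits into exact solutions. Theorems~\ref{main} and~\ref{geodesic} are proved in Section~\ref{orbits}, and Theorem~\ref{threshold} in Section~\ref{last}.

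\section{A mass-constrained profile in area-preserving charts}\label{profile}

We write $\la f,h\ra=\Re\int f\bar h$, on $\R^2$ or on $\Sigma$, and $\|\cdot\|_p$ for the $L^p$ norm. The Schwartz space on $\R^2$ is $\cS$. A quantity is $O(\lambda^\infty)$ if it is $O(\lambda^N)$ for every $N$.

\subsection{The ground state and the curvature constant}

Let $L_-=-\Delta+1-Q^2$, $\Lambda=1+y\cdot\nabla$, and $\cL f=L_+\Re f+iL_-\Im f$. We use the following standard facts; see \cite{W85,Kwong} and \cite[(1.20)--(1.24)]{MR}. The kernel of $\cL$ is spanned over $\R$ by $\partial_1Q,\partial_2Q,iQ$, and $\cL$ is an automorphism of the subspace of $\cS$ orthogonal to this kernel. There is a radial $\rho\in\cS$ such that
\begin{equation}\label{kernel}
 L_+\Lambda Q=-2Q,\quad L_+\rho=\tfrac14|y|^2Q,\quad L_-(yQ)=-2\nabla Q,\quad L_-(|y|^2Q)=-4\Lambda Q .
\end{equation}
Integration by parts gives
\begin{equation}\label{pairings}
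 \la Q,\Lambda Q\ra=0,\quad\la y_jQ,\partial_jQ\ra=-\tfrac m2,\quad\la|y|^2Q,\Lambda Q\ra=-I_2,\quad\la\rho,Q\ra=\tfrac{I_2}8 .
\end{equation}
The form $\la L_+f,f\ra$ is nonnegative on real functions orthogonal to $Q$, and for all $f\in H^1(\R^2)$,
\begin{equation}\label{coerciveE}
 \la\cL f,f\ra\ge c\|f\|_{H^1}^2-C\big(\la f,Q\ra^2+|\la f,yQ\ra|^2+\la f,|y|^2Q\ra^2+\la f,i\rho\ra^2\big).
\end{equation}

Put $Sf=-\frac14\dv(|y|^2\nabla f)$, so that \eqref{phi} reads $L_+\varphi=SQ$.

\begin{lemma}\label{sign}
One has $\la\varphi,Q\ra=0$ and
\[
 \|\varphi\|_2^2-\la S\varphi+3Q\varphi^2,\Lambda Q\ra=\la L_+\varphi,\varphi\ra>0 .
\]
\end{lemma}

\begin{proof}
The operator $S$ is symmetric and commutes with the skew-symmetric operator $\Lambda$. Hence $-2\la\varphi,Q\ra=\la SQ,\Lambda Q\ra=0$, and so $\la L_+\varphi,\varphi\ra\ge0$. If equality held, $\varphi$ would minimize the form on $Q^\perp$, and $SQ=L_+\varphi$ would be a multiple of $Q$. This is false, since $SQ\sim-\frac14|y|^2Q$ at infinity.

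For the identity, we have $\la S\varphi,\Lambda Q\ra=\la\varphi,\Lambda SQ\ra=-\la\Lambda\varphi,L_+\varphi\ra$. Integrating by parts,
\[
 \la\Lambda\varphi,L_+\varphi\ra=\|\nabla\varphi\|_2^2-3\int Q^2\varphi^2+3\int Q\,\Lambda Q\,\varphi^2 .
\]
Therefore $\la S\varphi+3Q\varphi^2,\Lambda Q\ra=-\|\nabla\varphi\|_2^2+3\int Q^2\varphi^2$, as required.
\end{proof}

\subsection{Moving charts}

Let $e:\R^2\to T_x\Sigma$ be an orthonormal frame. In the normal coordinates $\widetilde X$ defined by $e$, the area form is $j(\widetilde X)\,d\widetilde X$. Define new coordinates by
\[
 X=\widetilde X\Big(2\int_0^1\tau j(\tau\widetilde X)\,d\tau\Big)^{1/2},
\]
and let $\Phi_e:\{|X|<r_0\}\to\Sigma$ be the resulting chart. It is smooth in $(e,X)$ and equivariant under $O(2)$. If $J(r,\vartheta)\,dr\,d\vartheta$ is the area form in geodesic polar coordinates, then $R=|X|$ satisfies $R\,\partial_rR=J$. Thus the area form is $dX$, and
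\[
 \Delta=\dv(G\nabla\,\cdot\,),\qquad G=I+H(e,X).
\]

Now let the base point move with velocity $ev$, $v\in\R^2$, and transport $e$ in parallel. Define $Y=v+Z(e,v,X)$ by $\partial_t\Phi_e=d\Phi_e(Y)$. This field is linear in $v$. It is divergence free because every chart preserves area. We denote by $H_k$ and $Z_k$ the terms of degree $k$ in the Taylor expansions of $H$ and $Z$ at $X=0$.

\begin{lemma}\label{jets}
One has $H,Z=O(|X|^2)$. For $X=R\omega$ with $|\omega|=1$,
\begin{gather*}
 H_2=\frac{KR^2}4\big(\omega^\perp\otimes\omega^\perp-\omega\otimes\omega\big),\qquad
 \omega\cdot H_4\omega=-\frac{R^4}{24}\nabla^2K(\omega,\omega),\\
 Z_2=-\frac{KR^2}8\big((v\cdot\omega)\omega+3(v\cdot\omega^\perp)\omega^\perp\big),
\end{gather*}
where $K$ and its derivatives are evaluated at $x$.
\end{lemma}

\begin{proof}
Along the ray of direction $\omega$, put $a=R^2/2$. Then $\partial_ra=J$, and the Jacobi equation $\partial_r^2J=-KJ$ becomes
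\[
 \partial_a^2(J^2/2)=-K,\qquad J^2/2=a+O(a^2).
\]
Since $r=R+O(R^3)$, the curvature on the ray is
\[
 K(x)+R\,\nabla K\cdot\omega+\tfrac12R^2\nabla^2K(\omega,\omega)+O(R^3).
\]
Two integrations give
\[
 (\partial_rR)^2=\frac{J^2}{R^2}=1-\frac{KR^2}4-\frac{2R^3}{15}\nabla K\cdot\omega-\frac{R^4}{24}\nabla^2K(\omega,\omega)+O(R^5).
\]
In particular $\partial_\vartheta R=O(R^4)$. The entries of $G$ in the basis $(\omega,\omega^\perp)$ are
\[
 (\partial_rR)^2+J^{-2}(\partial_\vartheta R)^2,\qquad RJ^{-2}\partial_\vartheta R,\qquad R^2J^{-2}.
\]
This proves the assertions on $H$.

At fixed $\widetilde X$, the derivative $\partial_t\exp(e\widetilde X)$ is the Jacobi field along the ray with initial value $ev$ and initial derivative zero. It equals
\[
 (v\cdot\omega)\partial_r+\big(1-\tfrac12Kr^2+O(r^3)\big)(v\cdot\omega^\perp)J^{-1}\partial_\vartheta .
\]
In the coordinates $X$, up to $O(R^3)$, we have $\partial_r=(1-KR^2/8)\omega$ and $J^{-1}\partial_\vartheta=(1+KR^2/8)\omega^\perp$. The time dependence of the map $\widetilde X\mapsto X$ also contributes $O(R^3)$. The formula for $Z_2$ follows.
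\end{proof}

\subsection{The profile and the reduced system}

The parameters are $z=(\gamma,x,v,\lambda,\beta)$, where $v\in T_x\Sigma$ is identified with its components in a frame $e$. Along a curve, the frame is always parallel. Fix a radial cutoff $\chi$ supported in $|X|<r_0$ and equal to one near zero. For $f\in\cS$, define a function on $\Sigma$ by
\[
 (\cT_zf)(\Phi_e(X))=\chi(X)\,\frac{e^{i(\gamma+\theta(X))}}\lambda f\Big(\frac X\lambda\Big),\qquad
 \theta(X)=\frac{v\cdot X}2+\frac{\beta|X|^2}{4\lambda}.
\]

\begin{proposition}\label{reduction}
Fix $R_0>0$. On the set $|v|+|\beta|\le R_0$, $|\lambda|\le\lambda_0$, with $\lambda_0$ small, there are smooth $O(2)$-equivariant functions $V$, $\tilde q$ and $P$ of $(e,v,\lambda,\beta)$, with values in $\R^2$, $\R$ and $\cS$, satisfying
\[
 P=Q+\lambda^2K\varphi+O(\lambda^3),\qquad\tilde q=q(x,v)+O(|\lambda|+|\beta|),
\]
and having the following properties. Let $\cX$ be the vector field of the system
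\begin{equation}\label{ode}
 \dot x=v,\quad D_tv=\frac{G_2}{2m}\nabla K+\lambda V,\quad\dot\lambda=\beta,\quad\dot\beta=\lambda\tilde q,\quad\dot\gamma=\frac1{\lambda^2}+\frac{|v|^2}4 .
\end{equation}
For $\lambda>0$, the function $U_z=\cT_zP$ has mass $m$ and energy
\begin{equation}\label{energy}
 E(U_z)=\tfrac18\big(m|v|^2+I_2\beta^2-G_2K(x)\big)+O(\lambda).
\end{equation}
Moreover,
\begin{equation}\label{residual}
 \Psi_z:=iDU_z[\cX]+\Delta U_z+|U_z|^2U_z=O(\lambda^\infty)\quad\text{in every }H^k(\Sigma).
\end{equation}
If $K$ is constant, then $V$ and $\tilde q$ do not depend on $e$.
\end{proposition}

\begin{proof}
\emph{The profile equation.} In the moving chart, \eqref{nls} reads
\[
 i\partial_tu-iY\cdot\nabla u+\dv(G\nabla u)+|u|^2u=0 .
\]
Insert $u=\lambda^{-1}e^{i(\gamma+\theta)}P(y)$, $y=X/\lambda$, with $\dot x=v$, $\dot\lambda=\beta$ and $\dot\gamma$ as in \eqref{ode}. Note that $\nabla_X\theta=A/2$, where $A=v+\beta y$. After multiplication by $\lambda^3e^{-i(\gamma+\theta)}$, the left side becomes
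\begin{equation}\label{F}
\begin{split}
 \mathcal F={}&i\lambda^2\dot P+\dv(G\nabla P)-P+|P|^2P-\lambda^3\Big(\frac{\dot v\cdot y}2+\frac{\dot\beta|y|^2}4\Big)P\\
 &+i\lambda\Big(B\cdot\nabla P+\frac12(\dv B)P\Big)+\lambda^2WP,
\end{split}
\end{equation}
where
\[
 B=HA-Z,\qquad W=\tfrac12Z\cdot A-\tfrac14A\cdot HA .
\]
The coefficients $G,H,Z$ are evaluated at $\lambda y$, spatial derivatives are taken in $y$, and we have used $\dv Z=0$. Both $B$ and $W$ are $O(\lambda^2)$. The linear operators in \eqref{F} other than $i\lambda^2\partial_t$ are symmetric, so
\begin{equation}\label{massid}
 \Im\int\mathcal F\,\bar P=\frac{\lambda^2}2\frac d{dt}\int|P|^2 .
\end{equation}

\emph{Formal solution.} We seek power series
\[
 P=Q+\sum_{j\ge2}\lambda^jP_j,\qquad\dot v=\sum_{j\ge0}\lambda^jV_j,\qquad\dot\beta=\sum_{j\ge0}\lambda^jb_j
\]
with $\mathcal F=0$ and $\int|P|^2=m$. The coefficients are smooth in $e$ and polynomial in $(v,\beta)$, and $\dot P$ is computed by the chain rule. By Lemma~\ref{jets}, $\dv(H_2\nabla f)=KSf$ for radial $f$. Hence $P_2=K\varphi$ removes the term of order two in $\mathcal F$. It creates no mass at that order, by Lemma~\ref{sign}.

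Let $j\ge3$. Suppose that the $P_k$ with $k<j$, and the $V_k,b_k$ with $k<j-3$, have been chosen so that the truncated series satisfy
\[
 \mathcal F=\lambda^jR_j+O(\lambda^{j+1}),\qquad\int|P|^2=m+\lambda^jm_j+O(\lambda^{j+1}).
\]
A time derivative lowers the order in $\lambda$ by at most one. The right side of \eqref{massid} is therefore $O(\lambda^{j+1})$, and so $\la\Im R_j,Q\ra=0$. To pass to the next order we must solve
\begin{equation}\label{step}
 \cL P_j=R_j-\Big(\frac{V_{j-3}\cdot y}2+\frac{b_{j-3}|y|^2}4\Big)Q,\qquad2\la P_j,Q\ra=-m_j .
\end{equation}
Set
\begin{equation}\label{laws}
 V_{j-3}=-\frac4m\la R_j,\nabla Q\ra,\qquad b_{j-3}=\frac4{I_2}\big(m_j-\la R_j,\Lambda Q\ra\big).
\end{equation}
By \eqref{pairings}, the right side of the first equation in \eqref{step} is now orthogonal to $\ker\cL$. Let $P_j\in\cS$ be its unique solution orthogonal to $\ker\cL$. Pairing with $\Lambda Q$ and using \eqref{kernel} gives the second equation. The choices are unique, hence equivariant. When $K$ is constant, they do not depend on $e$, because $G$ and $Y$ do not.

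\emph{The first coefficients.} For $j=3$, we have $m_3=0$, and $\Re R_3=\dv(H_3\nabla Q)$ is odd in $y$. Thus $b_0=0$, and $V_0$ depends only on $e$. For $j=4$, we have $m_4=K^2\|\varphi\|_2^2$. At $\beta=0$, the terms of order four containing $\dot P$ or $B$ are purely imaginary, so that
\[
 \Re R_4=\dv(H_4\nabla Q)+K^2(S\varphi+3Q\varphi^2)+\big(\tfrac12Z_2\cdot v-\tfrac14v\cdot H_2v\big)Q .
\]
Since $H_4$ is homogeneous of degree four, differentiation of $\int H_4\nabla Q\cdot\nabla Q$ along the $L^2$ dilations of $Q$ gives
\[
 \la\dv(H_4\nabla Q),\Lambda Q\ra=\int H_4\nabla Q\cdot\nabla Q=-\frac{G_4}{48}\Delta K .
\]
The last equality uses Lemma~\ref{jets} and the radial symmetry of $Q$. By the same lemma, the angular mean of $\frac12Z_2\cdot v-\frac14v\cdot H_2v$ is $-K|v|^2|y|^2/8$. This term contributes $K|v|^2I_2/8$ to $\la R_4,\Lambda Q\ra$. Lemma~\ref{sign} and \eqref{laws} now yield
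\[
 b_1\big|_{\beta=0}=\frac4{I_2}\Big(K^2\la L_+\varphi,\varphi\ra+\frac{G_4}{48}\Delta K-\frac{I_2}8K|v|^2\Big)=q(x,v).
\]

\emph{Summation.} Multiply the $j$-th term of each series by a cutoff in $\lambda/\lambda_j$, with $\lambda_j\to0$ rapidly. By Borel's argument this gives smooth equivariant functions, with values in $\cS$, $\R^2$ and $\R$, having the prescribed Taylor series in $\lambda$. The function $\chi(\lambda y)P$ is smooth in $\lambda$ with values in $\cS$, and has the same series as $P$. Its mass is thus $m+O(\lambda^\infty)$. We multiply $P$ by a smooth factor $1+O(\lambda^\infty)$ to make this mass exactly $m$. The expression \eqref{F} for $\chi(\lambda y)P$ has zero Taylor series, and \eqref{residual} follows, provided that we identify $V_0$.

The quantity $\lambda^2E(U_z)$ is smooth up to $\lambda=0$. The Euclidean energy of $P$ is $O(\lambda^4)$, because $P-Q=O(\lambda^2)$, the two masses agree up to $O(\lambda^\infty)$, and $Q$ is a zero-energy critical point at fixed mass. The matrix $H_2$ contributes $-\lambda^2G_2K/8$ and the phase contributes $\frac18\lambda^2\int|A|^2Q^2$. All other terms are $O(\lambda^3)$. This proves \eqref{energy}, with a smooth remainder. Since the residual is $O(\lambda^\infty)$, so is the derivative of $E(U_z)$ along the reduced flow. At $\lambda=\beta=0$ this says that $2m\,v\cdot V_0=G_2\,v\cdot\nabla K$ for all $v$. Hence $V_0=G_2\nabla K/(2m)$.
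\end{proof}

The first four equations in \eqref{ode} form a closed system which is smooth across $\lambda=0$. By equivariance, this system and the function $U_z$ do not depend on the choice of frame.

\section{The terminal construction}\label{terminal}

This section proves the following result.

\begin{theorem}\label{shadow}
Let $z_*(t)$, $t<T\le\infty$, be an orbit of \eqref{ode} such that, for $t$ near $T$ and some $c>0$,
\begin{equation}\label{cone}
 |v_*|+|\beta_*|\le R_0-1,\qquad\lambda_*>0,\qquad\beta_*\le-c\lambda_*,\qquad\lambda_*(t)\to0 .
\end{equation}
Then there are $t_0<T$ and a smooth solution $u$ of \eqref{nls} on $[t_0,T)$, of mass $m$, such that
\[
 \|u(t)-U_{z_*(t)}\|_{H^k}=O(\lambda_*(t)^\infty)\qquad\text{for every }k .
\]
\end{theorem}

\subsection{Coordinates and the constrained Hessian}

Put $\|w\|_\lambda^2=\|w\|_2^2+\lambda^2\|\nabla w\|_2^2$. We write $f=\cO(\delta)$ if $\lambda^k\|f\|_{H^k}\lesssim_k\delta$ for every $k\ge0$. This implies $\|f\|_\infty\lesssim\delta/\lambda$. For a variation $\zeta=(\delta\gamma,\delta x,\delta v,\delta\lambda,\delta\beta)$ of the parameters, set
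\begin{gather*}
 |\zeta|_\lambda=|\delta\gamma|+\lambda^{-1}(|\delta x|+|\delta\lambda|)+\lambda(|\delta v|+|\delta\beta|),\\
 \Gamma_\zeta=i\,\delta\gamma-\frac{\delta x}\lambda\cdot\nabla-\frac{\delta\lambda}\lambda\Lambda+\frac{i\lambda}2\delta v\cdot y+\frac{i\lambda}4\delta\beta\,|y|^2 .
\end{gather*}
Let $\Xi$ be the vector field on $\Sigma$ equal to $\chi(X)v$ in the chart $\Phi_e$, and let $\cD=\Xi\cdot\nabla+\frac12\dv\Xi$. The operator $\cD$ is skew-symmetric. With $U=U_z$, define the symmetric real-linear operator
\[
 \cL_zw=-\lambda^2\Delta w+w+i\lambda^2\cD w-\lambda^2(2|U|^2w+U^2\bar w).
\]

\begin{lemma}\label{transport}
For fixed $f,f'\in\cS$, uniformly in the parameters,
\begin{gather}
 \la\cT_zf,\cT_zf'\ra=\la f,f'\ra+O(\lambda^\infty),\qquad\cL_z\cT_zf=\cT_z\cL f+\cO(\lambda),\label{t1}\\
 D(\cT_zf)[\zeta]=\cT_z\Gamma_\zeta f+\cO(\lambda|\zeta|_\lambda),\qquad DU[\zeta]=\cT_z\Gamma_\zeta Q+\cO(\lambda|\zeta|_\lambda),\label{t2}\\
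 DU[\cX]-i\lambda^{-2}U+\cD U=\cO(1+|\beta|/\lambda).\label{t3}
\end{gather}
\end{lemma}

\begin{proof}
In the variable $y$ we have $G-I=O(\lambda^2|y|^2)$, $Y-v=O(\lambda^2|v||y|^2)$ and $\lambda\nabla_X\theta=O(\lambda(1+|y|))$. Powers of $y$ are absorbed by the Schwartz factors, and derivatives of $\chi$ cost $O(\lambda^\infty)$. Since $P=Q+O(\lambda^2)$, this gives \eqref{t1} and \eqref{t2}.

In the chart, up to cutoff errors,
\[
 DU[\cX]=i(\dot\gamma+\partial_t\theta)U-Y\cdot\nabla U+\cT_z\big(\dot P-(\beta/\lambda)\Lambda P\big).
\]
Here $\dot\gamma-\lambda^{-2}$ and $\dot P$ are bounded, and $\partial_t\theta=O(1+|y|^2)$. Also $(\Xi-Y)\cdot\nabla U=\cO(1)$, because the two fields agree at $X=0$. This proves \eqref{t3}.
\end{proof}

Let $\mathcal Z$ be the real span of the seven functions
\[
 y_jQ,\qquad|y|^2Q,\qquad i\partial_jQ,\qquad i\Lambda Q,\qquad i\rho\qquad(j=1,2).
\]
By \eqref{pairings}, the pairing between the seven-dimensional space $\{\Gamma_\zeta Q\}$ and $\mathcal Z$ is nondegenerate, with a triangular matrix. By \eqref{kernel},
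\begin{equation}\label{closed}
 \cL\Gamma_\zeta Q\in\mathcal Z+\R Q,\qquad\cL(i\mathcal Z)\subset\mathcal Z+\R Q .
\end{equation}
The second derivatives of $U_z$ and $\cT_zf$ with respect to the parameters are $\cO(1)$ for the norm $|\cdot|_\lambda$. The implicit function theorem therefore applies uniformly. If $\|u-U_{z_*}\|_2$ and $\lambda_*$ are small, there is a unique nearby $z$ such that
\begin{equation}\label{decomp}
 u=U_z+w,\qquad\la w,\cT_zf\ra=0\quad(f\in\mathcal Z),
\end{equation}
and $|z-z_*|_{\lambda_*}\lesssim\|u-U_{z_*}\|_2$. If $M(u)=m$, then $2\la w,U_z\ra=-\|w\|_2^2$, whence
\begin{equation}\label{massdir}
 |\la w,\cT_zQ\ra|\lesssim\lambda^2\|w\|_2+\|w\|_2^2 .
\end{equation}

\begin{lemma}\label{coercive}
Suppose that $w$ is orthogonal to $\cT_z(y_jQ)$, $\cT_z(|y|^2Q)$ and $\cT_z(i\rho)$, and satisfies \eqref{massdir}. If $\lambda$ and $\|w\|_2$ are small, then $\la\cL_zw,w\ra\asymp\|w\|_\lambda^2$.
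\end{lemma}

\begin{proof}
The upper bound is immediate, and the term containing $\cD$ is $O(\lambda\|w\|_\lambda^2)$. Take a quadratic partition $\chi_1^2+\chi_2^2=1$, with $\chi_1=1$ for $|X|\le\lambda^{1/2}$ and $\chi_1=0$ for $|X|\ge2\lambda^{1/2}$. The localization error is $O(\lambda\|w\|_2^2)$. On the support of $\chi_2$ the potential is $O(\lambda^\infty)$.

Write $\chi_1w=\lambda^{-1}e^{i(\gamma+\theta)}f(X/\lambda)$. On the support of $\chi_1$ we have $G=I+O(\lambda)$ and $\lambda|\nabla\theta|\lesssim\lambda^{1/2}$. The quadratic form of $\chi_1w$ thus equals $\la\cL f,f\ra+O(\lambda^{1/2}\|w\|_\lambda^2)$. All pairings in \eqref{coerciveE} are $o(1)\|w\|_2$ by hypothesis. The lower bound follows.
\end{proof}

\subsection{The modulation equations and the energy estimate}

Let $t_n\uparrow T$, and let $u_n$ be the smooth solution of \eqref{nls} with $u_n(t_n)=U_{z_*(t_n)}$. It has mass $m$. Since $H^2(\Sigma)$ is an algebra, it continues smoothly as long as its $H^2$ norm is bounded. Put $U_*=U_{z_*}$ and $h=u_n-U_*$. We work on an interval $[t_1,t_n]$, with $t_1$ near $T$, on which
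\begin{equation}\label{boot}
 \|h(t)\|_{H^2}\le\lambda_*(t)^{20}.
\end{equation}
All constants below are independent of $n$ and $t_1$.

We shall use one form of Gronwall's lemma. By \eqref{cone}, $1+|\beta_*|/\lambda_*\lesssim-\dot\lambda_*/\lambda_*$. Consequently,
\begin{equation}\label{gronwall}
 F(t_n)=0,\quad|\dot F|\le C\Big(1+\frac{|\beta_*|}{\lambda_*}\Big)|F|+O(\lambda_*^\infty)\quad\Longrightarrow\quad F=O(\lambda_*^\infty).
\end{equation}
Indeed, the integrating factor between $t$ and $t'>t$ is at most $(\lambda_*(t)/\lambda_*(t'))^{C'}$. For $N>C'$, its product with $\lambda_*(t')^N$ has integral $O(\lambda_*(t)^N)$.

\begin{proposition}\label{low}
Under \eqref{boot}, $\|h\|_{H^1}=O(\lambda_*^\infty)$.
\end{proposition}

\begin{proof}
Decompose $u_n=U+w$ as in \eqref{decomp}, with $U=U_{z(t)}$. The parameters are $C^1$ in time, $z(t_n)=z_*(t_n)$, and $w(t_n)=0$. By \eqref{boot},
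\[
 \lambda\asymp\lambda_*,\qquad|\beta-\beta_*|\lesssim\lambda^{19},\qquad\|w\|_{H^2}\lesssim\lambda^{18}.
\]
Put $\zeta=\dot z-\cX(z)$ and $\mathcal A=i\lambda^{-2}-\cD$. The equation for $w$ is
\begin{equation}\label{weq}
 \partial_tw=-i\lambda^{-2}\cL_zw+\mathcal Aw-DU[\zeta]+i\mathcal N+i\Psi_z,
\end{equation}
where $\mathcal N=2U|w|^2+\bar Uw^2+|w|^2w$. Since $\|w\|_\infty\lesssim\lambda^{18}$, we have $\|\mathcal N\|_2\lesssim\|w\|_2$ and $\|\mathcal N\|_\lambda\lesssim\|w\|_\lambda$.

\emph{Modulation.} Differentiate $\la w,\cT_zf\ra=0$ for $f$ in a fixed basis of $\mathcal Z$. The vector $\cX$ is $\lambda^{-2}\partial_\gamma$ plus a vector of norm $O(\lambda^{-1})$. Hence \eqref{t2} gives
\[
 \partial_t\cT_zf=i\lambda^{-2}\cT_zf+\cO(\lambda^{-1}+|\zeta|_\lambda).
\]
The first term cancels the contribution of $i\lambda^{-2}w$ in \eqref{weq}. The contribution of $\cD w$ is $O(\lambda^{-1}\|w\|_2)$. By \eqref{t1}, \eqref{closed} and \eqref{massdir},
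\[
 \la-i\cL_zw,\cT_zf\ra=\la w,\cL_z\cT_z(if)\ra=O(\lambda\|w\|_2).
\]
It follows that
\[
 |\la DU[\zeta],\cT_zf\ra|\lesssim(\lambda^{-1}+|\zeta|_\lambda)\|w\|_2+O(\lambda^\infty).
\]
By \eqref{t2} and the nondegeneracy of the pairing,
\begin{equation}\label{mod}
 |\zeta|_\lambda\lesssim\lambda^{-1}\|w\|_2+O(\lambda^\infty).
\end{equation}
In particular, $|\zeta|_\lambda\lesssim\lambda^{17}$.

\emph{Energy.} Let $\mathcal H=\la\cL_zw,w\ra$. The first term on the right of \eqref{weq} is orthogonal to $\cL_zw$. Therefore
\begin{equation}\label{Hdot}
 \dot{\mathcal H}=\la(\partial_t\cL_z)w,w\ra+2\la\cL_zw,\mathcal Aw\ra-2\la w,\cL_zDU[\zeta]\ra+2\la\cL_zw,i\mathcal N+i\Psi_z\ra .
\end{equation}
The last term is $O(\|w\|_\lambda^2)+O(\lambda^\infty)$. By \eqref{t1}, \eqref{t2}, \eqref{closed} and \eqref{massdir}, the third is $O(\lambda|\zeta|_\lambda\|w\|_2)$. By \eqref{mod} it obeys the same bound as the last.

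To treat the first two terms, write $\mathcal H=\mathcal K(w)-\lambda^2\mathcal P(U,w)$, where
\[
 \mathcal K(w)=\|w\|_\lambda^2+\lambda^2\la i\cD w,w\ra,\qquad
 \mathcal P(U,w)=\int\big(2|U|^2|w|^2+\Re(\bar U^2w^2)\big).
\]
The form $\mathcal K$ is invariant under phase rotation. Its derivative in the direction $\cD w$ is $O(\|w\|_\lambda^2)$, because $[\Delta,\cD]$ is a second-order operator with bounded smooth coefficients and $\la i\cD w,\cD w\ra=0$. The time derivatives of $\Xi$ and of the factors $\lambda^2$ in $\mathcal H$ contribute $O((1+|\beta|/\lambda)\|w\|_\lambda^2)$.

The form $\mathcal P$ is invariant under simultaneous phase rotation of $U$ and $w$. Its derivative in the direction $(\cD U,\cD w)$ is the integral of its density against $\dv\Xi$. Thus
\[
 D\mathcal P[\partial_tU,\mathcal Aw]=D\mathcal P[\partial_tU-\mathcal AU,0]+O(\lambda^{-2}\|w\|_2^2).
\]
By \eqref{t2}, \eqref{t3} and \eqref{mod}, $\|\partial_tU-\mathcal AU\|_\infty\lesssim\lambda^{-1}(1+|\beta|/\lambda)$, while $\|U\|_\infty\lesssim\lambda^{-1}$. Collecting these bounds and using Lemma~\ref{coercive}, we obtain
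\[
 |\dot{\mathcal H}|\lesssim(1+|\beta_*|/\lambda_*)\mathcal H+O(\lambda_*^\infty).
\]
By \eqref{gronwall}, $\|w\|_\lambda=O(\lambda_*^\infty)$.

\emph{Parameters.} Now \eqref{mod} shows that $(x,v,\lambda,\beta)$ solves the first four equations of \eqref{ode} up to $O(\lambda_*^\infty)$. That system is Lipschitz on a compact set. Apply \eqref{gronwall} to the distance between this curve and $(x_*,v_*,\lambda_*,\beta_*)$, measured in any smooth metric. The distance is $O(\lambda_*^\infty)$. The last equation in \eqref{ode} then gives $\gamma-\gamma_*=O(\lambda_*^\infty)$. Hence $U_z-U_*=O(\lambda_*^\infty)$ in $H^1$, and the proposition follows.
\end{proof}

\subsection{Higher regularity and passage to the limit}

\begin{proposition}\label{high}
Under \eqref{boot}, $\|h\|_{H^k}=O(\lambda_*^\infty)$ for every $k$.
\end{proposition}

\begin{proof}
The difference satisfies
\[
 \partial_th=i\big(\Delta h+2|U_*|^2h+U_*^2\bar h+\mathcal N_*+\Psi_{z_*}\big),\qquad\mathcal N_*=2U_*|h|^2+\bar U_*h^2+|h|^2h .
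\]
Fix $j\ge1$. Every fixed derivative of $U_*$ and $\partial_tU_*$ is bounded by a power of $\lambda_*^{-1}$. Tame product estimates and \eqref{boot} give
\[
 \|\mathcal N_*\|_{H^{2j}}\lesssim\|h\|_{H^{2j}}+\lambda_*^{-C_j}\|h\|_{H^{2j-1}} .
\]
Put $h_j=\Delta^jh$ and
\[
 \mathcal E_j=\|h_j\|_2^2+\Re\int U_*^2\,\bar h_{j-1}\bar h_j .
\]
Call a term admissible if it is bounded by a constant times
\[
 \|h\|_{H^{2j}}^2+\lambda_*^{-C_j}\|h\|_{H^{2j}}\big(\|h\|_{H^{2j-1}}+\|\Psi_{z_*}\|_{H^{2j}}\big).
\]
The real potential $2|U_*|^2$ drops out at top order. Up to admissible terms, the derivative of $\|h_j\|_2^2$ is therefore $2\Re\int iU_*^2\bar h_j^2$, and the derivative of the correction is
\[
 -\Re\int iU_*^2\big(\bar h_j^2+\bar h_{j-1}\Delta\bar h_j\big).
\]
After two integrations by parts, the latter equals $-2\Re\int iU_*^2\bar h_j^2$ plus admissible terms. So $\dot{\mathcal E}_j$ is admissible.

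Interpolate $H^{2j-1}$ between $L^2$ and $H^{2j}$, and use Young's inequality and Proposition~\ref{low}. This gives
\[
 \|h\|_{H^{2j}}^2\lesssim|\mathcal E_j|+O(\lambda_*^\infty),\qquad|\dot{\mathcal E}_j|\lesssim|\mathcal E_j|+O(\lambda_*^\infty).
\]
We conclude by \eqref{gronwall}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{shadow}]
Proposition~\ref{high} improves \eqref{boot} to $\|h\|_{H^2}\le C\lambda_*^{21}$. Choose $t_0$ so that $C\lambda_*(t_0)\le\frac12$. By continuity, every $u_n$ exists on $[t_0,t_n]$ and satisfies the estimates of Proposition~\ref{high} there, uniformly in $n$. On compact subintervals of $[t_0,T)$, the sequence is bounded in $C^1_tH^k$ for every $k$. A subsequence converges in every $C_tH^k$. Its limit is a smooth solution of mass $m$ satisfying the same estimates.
\end{proof}

\section{Exponentially concentrating orbits}\label{orbits}

We first read off the norms of the solution given by Theorem~\ref{shadow}.

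\begin{lemma}\label{norms}
As $t\to T$, this solution satisfies $E(U_{z_*(t)})\to E(u)$,
\[
 \int\psi|u(t)|^2-m\psi(x_*(t))\to0\quad(\psi\in C(\Sigma)),\qquad
 \lambda_*^s\|u(t)\|_{H^s}\to\|Q\|_{\dot H^s(\R^2)}\quad(s>0).
\]
\end{lemma}

\begin{proof}
The error is $O(\lambda_*^\infty)$ in every Sobolev norm, so it suffices to consider $U_z=\cT_zQ+\cO(\lambda^2)$. The first two assertions are then immediate. Let $\nu_z$ be the spectral measure of $-\lambda^2\Delta$ associated with $U_z$. For $f\in\cS$ we have $(1-\lambda^2\Delta)\cT_zf=\cT_z(1-\Delta)f+\cO(\lambda)$. Hence, for every integer $k\ge0$,
\[
 \int(1+\tau)^{-k}\,d\nu_z(\tau)\longrightarrow\la(1-\Delta)^{-k}Q,Q\ra\qquad(\lambda\to0).
\]
By the Stone--Weierstrass theorem, $\nu_z$ converges weakly to the spectral measure of the Euclidean operator $-\Delta$ associated with $Q$. All moments of $\nu_z$ stay bounded. Therefore $\int(\lambda^2+\tau)^sd\nu_z\to\|Q\|_{\dot H^s}^2$.
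\end{proof}

Along an orbit of \eqref{ode}, the scale and the ratio $\omega=-\beta/\lambda$ satisfy
\begin{equation}\label{riccati}
 \ddot\lambda=\tilde q\lambda,\qquad\dot\omega=\omega^2-\tilde q .
\end{equation}

\begin{lemma}\label{hill}
Let $\ddot\lambda=\tilde q(t)\lambda$ on $[0,\infty)$, with $\lambda(0)>0$ and $\lambda(t)\to0$. Suppose that $\kappa^2/4\le\tilde q\le4\kappa^2$ and $\tilde q=\kappa^2+O(e^{-ct})$ for some $c>0$. Then $\lambda>0$, $\omega=\kappa+O(e^{-ct})$, and $\lambda\sim A^{-1}e^{-\kappa t}$ for some $A>0$.
\end{lemma}

\begin{proof}
The function $\lambda^2$ is convex and tends to zero, so it is nonincreasing. If it vanished once, it would vanish from then on, contradicting uniqueness for the linear equation. Thus $\omega$ is finite and nonnegative. By \eqref{riccati}, a value above $2\kappa$ would make it blow up. It is therefore bounded. Integrating
\[
 \frac d{dt}(\omega-\kappa)=(\omega+\kappa)(\omega-\kappa)+O(e^{-ct})
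\]
backwards from infinity gives the estimate on $\omega$. The one on $\lambda$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $R_0=2$. The point $(x,v,\lambda,\beta)=(x_0,0,0,0)$ is an equilibrium of the first four equations in \eqref{ode}. Its linearization is block triangular, and induces the system $\dot\lambda=\beta$, $\dot\beta=\kappa^2\lambda$ on the last two variables. The stable subspace projects onto the stable line $\beta=-\kappa\lambda$ of that system. So the local stable manifold, which exists whether or not the equilibrium is hyperbolic, contains points with $\lambda>0$ arbitrarily close to the equilibrium.

The orbit of such a point stays close to the equilibrium and converges to it exponentially. Lemma~\ref{hill} applies and gives \eqref{cone}. Theorem~\ref{shadow}, Lemma~\ref{norms} and \eqref{energy} yield the stated solution, after a translation in time.
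\end{proof}

\begin{proof}[Proof of Theorem~\ref{geodesic}]
(i) Take $R_0=\sigma+2$, and write $c(t)=c_0(\sigma t)$ with $c_0$ a unit-speed geodesic. Since $K$ is constant, $V$ and $\tilde q$ do not depend on the frame. By equivariance under reflections, $V$ is tangent to $c_0$ whenever $v$ is. Hence \eqref{ode} has solutions of the form $x=c_0(\tau)$, $v=pc_0'(\tau)$, where $\dot\tau=p$ and $(p,\lambda,\beta)$ solves a closed smooth system with $\dot p=O(\lambda)$.

The equilibrium $(\sigma,0,0)$ of this system has eigenvalues $0$ and $\pm\kappa$. Choose an orbit on its stable manifold with $\lambda>0$, and put
\[
 \tau(t)=\sigma t-\int_t^\infty(p-\sigma)\,dt' .
\]
Then $\operatorname{dist}(x(t),c(t))\to0$. We are free to start the orbit as close to the equilibrium as we wish. The constants in Section~\ref{terminal} are uniform over these orbits, so the solution of Theorem~\ref{shadow} is then defined from $t_0=0$. We conclude by Lemmas~\ref{hill} and~\ref{norms}.

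(ii) Put $\mathsf h=\frac12|v|^2-\frac{G_2}{2m}K(x)$. Since $\max K<0$, we can choose $\mathsf h_0$ so large that $q\ge9\kappa^2$ on the compact set $|\mathsf h-\mathsf h_0|\le1$. Choose $\kappa_+>2\kappa$ with $q\le\kappa_+^2/2$ on that set, and then choose $R_0$ large.

Start with $\mathsf h=\mathsf h_0$, a small $\lambda(0)>0$, and $\omega(0)\in[2\kappa,\kappa_+]$. As long as $\omega$ remains in this interval, $\lambda(t)\le\lambda(0)e^{-2\kappa t}$. Since $\dot{\mathsf h}=\lambda V\cdot v$, we retain $|\mathsf h-\mathsf h_0|<1$ and $4\kappa^2<\tilde q<\kappa_+^2$. By \eqref{riccati}, $\omega$ crosses each endpoint transversally and outwards. The initial values for which it exits below, and those for which it exits above, form two disjoint nonempty relatively open subsets of $[2\kappa,\kappa_+]$. By connectedness, some initial value belongs to neither. Its orbit satisfies \eqref{cone} and $\lambda\lesssim e^{-2\kappa t}$. Theorem~\ref{shadow} and Lemma~\ref{norms} finish the proof.
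\end{proof}

\section{The energy threshold at critical mass}\label{last}

It remains to show that concentration is impossible below the energy $E_*$. We use the sharp inequality $\|f\|_4^4\le\frac2m\|f\|_2^2\|\nabla f\|_2^2$ on $\R^2$ \cite{W83}. We also use its standard compactness property \cite{W86,Kwong}: if $\limsup\|f_n\|_2^2\le m$, $\limsup\|\nabla f_n\|_2^2\le m$ and $\liminf\|f_n\|_4^4\ge2m$, then $f_n\to Q$ in $H^1$ up to translations and phases.

\begin{proposition}\label{lower}
If $M(u_n)=m$ and $\|\nabla u_n\|_2\to\infty$, then $\liminf E(u_n)\ge E_*$.
\end{proposition}

\begin{proof}
We may assume that $E(u_n)$ is bounded above. With $\lambda_n=\sqrt m/\|\nabla u_n\|_2$, we then have $\lambda_n^2\|u_n\|_4^4\ge2m-o(1)$.

We first locate the mass by the averaging argument used on the torus in \cite{Chen}. Put $r_n=\lambda_n^{1/2}$, and let $\mu_n$ be the largest mass of $u_n$ in a ball of radius $r_n$. Take a radial cutoff $0\le\eta\le1$ supported in the unit disc. On a ball of radius $r_n$ the metric is Euclidean up to a factor $1+o(1)$. Apply the sharp inequality to $\eta(\operatorname{dist}(\cdot,a)/r_n)u_n$ and integrate over $a\in\Sigma$. Derivatives of the cutoff are negligible, since $r_n/\lambda_n\to\infty$. We obtain
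\[
 \|\eta\|_4^4\,\|u_n\|_4^4\le(1+o(1))\frac{2\mu_n}m\|\eta\|_2^2\,\|\nabla u_n\|_2^2 .
\]
Letting $\eta$ approach the indicator of the disc shows that $\mu_n\to m$.

Multiply $u_n$ by a cutoff equal to one on a ball realizing $\mu_n$ and supported in the doubled ball. The discarded part has mass $o(1)$. By the Gagliardo--Nirenberg inequality on $\Sigma$, the fourth power of its $L^4$ norm is $o(\lambda_n^{-2})$. The retained part, read in a chart and rescaled by $\lambda_n$, therefore satisfies the hypotheses of the compactness property. It carries asymptotically all of the mass and of the rescaled gradient norm. Hence there are parameters $z_n=(\gamma_n,x_n,0,\lambda_n,0)$ with $\|u_n-U_{z_n}\|_{\lambda_n}\to0$.

Keep $v=\beta=0$ and adjust $(\gamma,x,\lambda)$, using \eqref{pairings} and \eqref{t2}, so that $w=u_n-U_z$ satisfies the orthogonality conditions of Lemma~\ref{coercive}. We still have $\|w\|_\lambda\to0$, and \eqref{massdir} holds. Since $P=Q+\lambda^2K\varphi+O(\lambda^3)$,
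\[
 -\lambda^2\Delta U_z+U_z-\lambda^2|U_z|^2U_z=\cO(\lambda^3).
\]
Expand $\lambda^2E+\frac12M$ at $U_z$. The masses agree, so Lemma~\ref{coercive} gives
\[
 \lambda^2\big(E(u_n)-E(U_z)\big)=\tfrac12\la\cL_zw,w\ra+O(\lambda^3\|w\|_2)+O(\|w\|_\lambda^3)\ge-C\lambda^6 .
\]
By \eqref{energy}, $E(U_z)\ge E_*-O(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{threshold}]
(i) By Proposition~\ref{lower} and the conservation laws, the solution is bounded in $H^1$ on its lifespan. The inequality of Br\'ezis and Gallou\"et \cite{BG}, applied in charts, gives $\|u\|_\infty^2\lesssim\log(2+\|u\|_{H^2})$. Since $|\frac d{dt}\|u\|_{H^2}|\lesssim\|u\|_\infty^2\|u\|_{H^2}$, the $H^2$ norm stays finite on bounded intervals. The solution is therefore global.

(ii) Define $\beta_0<0$ by $I_2\beta_0^2=8E_0+G_2K(x_0)$, and take $R_0=|\beta_0|+2$. Consider the orbit of the first four equations in \eqref{ode} which passes through $(x_0,0,0,\beta_0)$ at time $T$. For $t<T$ near $T$, it has $\lambda\sim|\beta_0|(T-t)$ and satisfies \eqref{cone}. Theorem~\ref{shadow} provides a solution. Its energy is $E_0$ by \eqref{energy}. Its concentration and its blow-up rate follow from Lemma~\ref{norms}, since $\|\nabla Q\|_2^2=m$.
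\end{proof}

\end{document}
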